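# Stochastic Acceleration and Anomalous Spreading in a Fluctuating Random Potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a quantum or classical particle in $\mathbb R^d$, moving in a stationary Gaussian potential with finite correlation length and finite correlation time. The strength of the potential is arbitrary and fixed, and so is the smooth initial state. If the potential is differentiable in time, we prove that the mean kinetic energy grows like $t^{2/5}$. The mean square displacement then grows like $t^{12/5}$ for $d=1$ and like $t^2$ for $d\ge2$. If the potential has Brownian regularity in time, the three exponents are $1/2$, $5/2$ and $9/4$. We also find the limit law of the speed and, for differentiable potentials in $d\ge2$, that of the position.

**KEY WORDS:** stochastic acceleration, kinetic limit, time-dependent random potential, superdiffusion

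## 1. Introduction

This paper concerns the long-time motion of a particle with Hamiltonian
$$H(t)=\tfrac12P^2+V(t,X),\tag{1.1}$$
where $V$ is a stationary random field on $\mathbb R\times\mathbb R^d$ with short-range correlations. There is no friction, so one expects the particle to heat up indefinitely. The problem of stochastic acceleration, which goes back at least to Sturrock [21], is to determine how fast this happens and how far the particle travels.

A simple count suggests the answer. A particle with large momentum $p$ crosses about $|p|$ correlation cells per unit time. Each crossing turns it by an angle of order $|p|^{-2}$. It also changes the energy, by $|p|^{-1}$ if $V$ is differentiable in time and by $|p|^{-1/2}$ if $V$ fluctuates like a Brownian motion. If the crossings are independent, the direction is forgotten after a time $|p|^3$, and the energy doubles after a time $|p|^5$ or $|p|^4$, respectively. This leads to the following laws.

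| | $\langle P^2\rangle_t$ | $\langle X^2\rangle_t$, $d=1$ | $\langle X^2\rangle_t$, $d\ge2$ |
|---|---|---|---|
| differentiable in time | $t^{2/5}$ | $t^{12/5}$ | $t^2$ |
| Brownian regularity | $t^{1/2}$ | $t^{5/2}$ | $t^{9/4}$ |

These exponents have been debated in the physics literature. Golubović, Feng and Zeng [9] predicted $2/5$ and $12/5$ for $d=1$, and $1/2$ and $9/4$ for $d\geq2$. Rosenbluth [19] argued that the last two should be $2/5$ and $2$. Fokker–Planck and random walk descriptions were developed further in [1, 2], and faster-than-ballistic spreading was observed in an optical experiment [16].

The rigorous results known to us concern other situations.

- If $V$ is white in time, the moment equations close and $\langle X^2\rangle_t$ grows like $t^3$ [8, 10, 12].
- On the lattice the velocity is bounded, and Markovian potentials produce diffusion [13, 17].
- Energy growth on the circle under Markovian forcing is studied in [7].
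- In weak-coupling limits one obtains kinetic equations on finite intervals of kinetic time [3, 14, 18].
- Dolgopyat and Koralov [6] treat all times, for a fast classical particle in a static non-gradient force field with $d\ge4$.
- Soret and De Bièvre [20] analyze a Markov chain model of the scattering events.

To our knowledge, no entry of the table has been proved for (1.1), either quantum mechanically or classically. There are two obstacles. The radial motion is a very small effect, which correlations between crossings could mask. Moreover, the particle starts at low momentum and may return there, and in that region nothing is small.

We prove all six entries, in both mechanics, for Gaussian potentials of finite range. We obtain the constants as well, except for the displacement in $d=1$, where we prove matching upper and lower bounds. All results are averaged over the potential.

The method is taken from De Roeck, Fröhlich and Schnelli [5], who study a driven lattice particle weakly coupled to thermal reservoirs. They decompose the averaged dynamics into translation fibers and group its Dyson series into irreducible diagrams. The diagram with one line gives a linear Boltzmann operator, and they show that the others do not change its long-time predictions. Their argument rests on a small coupling and a spectral gap. We have neither, but the inverse momentum can replace the coupling: an irreducible diagram with $n$ vertices is of relative size $|p|^{1-2n}$. Hence the Boltzmann operator, which we analyze in Section 5, also governs the slow radial motion.

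In Section 6 we stop the expansion at a finite order and write it as a correction to the observable, in the manner of the perturbed test function method [15]. What is left over matters only at low momentum. In Section 7 we show, without perturbation theory, that the particle spends a vanishing fraction of time there. The proofs are completed in Section 8.

## 2. Definition of the model

### 2.1 Notations and conventions

We fix a positive smooth function $[p]$ of $|p|^2$ that equals $|p|$ for $|p|\ge1$. The sign $\lesssim$ hides constants independent of $p$ and $t$. A hat denotes the Fourier transform in $x$. For a random vector $\phi$ in a Hilbert space, $\|\phi\|_*:=(\mathbb E\|\phi\|^2)^{1/2}$.

We write $f\in\Sigma^m$ if $f$ is a smooth deterministic function of $p$ with
$$|\partial^\beta f(p)|\lesssim[p]^{m-|\beta|}\qquad\text{for all }|\beta|\ge1 .$$

### 2.2 The potential

Let $W$ be white noise on $\mathbb R\times\mathbb R^d$, and let $\mathbb E_t$ be the conditional expectation given the noise up to time $t$. We set
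$$V(t,x):=\int K(t-s,x-y)\,W(ds,dy),\qquad C(t,x):=\mathbb E\,V(t,x)V(0,0).$$
The assumptions on the kernel $K$ are stated in Section 3.1.

### 2.3 The particle

We treat the two mechanics together, using a parameter $\hbar\in\{0,1\}$.

- For $\hbar=1$, the Hilbert space is $L^2(\mathbb R^d)$, $\mathrm{Op}(a)$ is the Weyl quantization of $a(x,p)$, and $U_t$ is the propagator of (1.1) from time $0$ to time $t$.
- For $\hbar=0$, the Hilbert space is $L^2(\mathbb R^{2d})$, $\mathrm{Op}(a)$ is multiplication by $a$, and $U_t\psi=\psi\circ\Phi_t^{-1}$, where $\Phi_t$ is the Hamiltonian flow.

In both cases $X=\mathrm{Op}(x)$ and $P=\mathrm{Op}(p)$. The initial state $\psi$ is a deterministic normalized Schwartz function, and $\psi_t:=U_t\psi$. Thus, for $\hbar=0$, the initial phase space density is $|\psi|^2$. We write $\langle A\rangle_t:=\mathbb E\langle\psi_t,A\psi_t\rangle$.

The equation of motion reads
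$$\frac d{dt}U_t^*\mathrm{Op}(a)U_t=U_t^*\mathrm{Op}(p\cdot\nabla_xa+\mathcal B_ta)U_t.\tag{2.1}$$
Here $\mathcal B_t$ is linear in $V(t,\cdot)$, and a plane wave $e^{ik\cdot x}$ acts by
$$a\ \longmapsto\ -ie^{ik\cdot x}\int_{-1/2}^{1/2}du\;k\cdot\nabla_pa(x,p+\hbar uk).\tag{2.2}$$

Under Assumption A below, the dynamics is well defined, for standard reasons. By Fernique's theorem, the random variables
$$\sup_{|t|\le T,\,x}(1+|x|)^{-1/2}|\partial_x^\alpha V(t,x)|\tag{2.3}$$
have Gaussian tails. The time derivative of $X^\alpha P^\beta$ consists of terms of degree at most $|\alpha|+|\beta|$, if a derivative of $V$ is counted as having degree one. Gronwall's inequality, applied after cutting off $V$ at large $|x|$, therefore constructs $U_t$. It also shows that each $\|X^\alpha P^\beta\psi_t\|$ has moments of all orders, locally uniformly in $t$. The same holds if a potential linear in $x$ is added to $V$.

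## 3. Assumptions and Results

### 3.1 Assumptions

**Assumption A** *[Regularity and finite range]. The kernel $K$ is real, radial in $x$, and smooth on $[0,\infty)\times\mathbb R^d$. It vanishes unless $0\le t\le1$ and $|x|\le1$.*

**Assumption B** *[Non-degeneracy]. $\int K(t,x)\,dt\,dx\ne0$.*

Both are in force throughout. There is no restriction on the size of $K$. We distinguish two cases:
$$\nu:=5\quad\text{if }K(0,\cdot)\equiv0,\qquad\qquad\nu:=4\quad\text{otherwise}.$$
In the first case $V$ is differentiable in time, and in the second it has Brownian regularity.

The covariance $C$ is even in $t$, radial in $x$, smooth for $t\ge0$, and zero for $|t|\ge1$. We have $\partial_tC(0+,\cdot)=-\frac12K(0,\cdot)*K(0,\cdot)$, which vanishes if $\nu=5$. With $\bar K:=\int K\,dx_1$, define
$$D:=\begin{cases}-\partial_tC(0+,0)=\frac12\int K(0,x)^2\,dx,&\nu=4,\\[1mm]-\int_0^\infty\partial_t^2C(0+,re_1)\,dr=\frac12\int(\partial_t\bar K)^2,&\nu=5,\end{cases}$$
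and, for $d\ge2$,
$$B:=-\int_0^\infty\partial_{x_2}^2C(0,re_1)\,dr=\frac12\int(\partial_{x_2}\bar K)^2 .$$
These constants are positive, because $\bar K$ has compact support and is not identically zero.

### 3.2 Results

The following statements hold for $\hbar=1$ and for $\hbar=0$. We begin with the speed.

**Theorem 3.1** *[Heating]. Let $d\ge1$. For every $m>0$,*
$$\lim_{t\to\infty}t^{-m/\nu}\langle|P|^m\rangle_t=(\nu^2D)^{m/\nu}\,\frac{\Gamma((d+m)/\nu)}{\Gamma(d/\nu)}.$$
*The distribution of $|P|^\nu/(\nu^2Dt)$ converges to the Gamma distribution with shape parameter $d/\nu$.*

The second theorem describes the displacement.

**Theorem 3.2** *[Spreading].*

*i. Let $d\ge2$. As $t\to\infty$,*
$$\langle|X|^2\rangle_t\sim\frac2{(d-1)B}\int_0^t\langle|P|^5\rangle_s\,ds.$$
*The right side is asymptotic to $\frac{5dD}{(d-1)B}\,t^2$ if $\nu=5$, and to a positive multiple of $t^{9/4}$ if $\nu=4$.*

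*ii. Let $d=1$. There are $c_1,c_2>0$ such that, for all large $t$,*
$$c_1t^{2+2/\nu}\le\langle X^2\rangle_t\le c_2t^{2+2/\nu}.$$

In the ballistic case the whole profile can be computed.

**Theorem 3.3** *[Limit profile]. Let $d\ge2$ and $\nu=5$. For every $\xi\in\mathbb R^d$,*
$$\lim_{t\to\infty}\langle e^{i\xi\cdot X/t}\rangle_t=\big(\cosh(v|\xi|)\big)^{-d/5},\qquad v^2:=\frac{25D}{d(d-1)B}.$$

The limiting constants do not depend on $\hbar$ or $\psi$. The spreading velocity $v$ does not even depend on the amplitude of the potential.

## 4. Strategy of proofs and discussion

### 4.1 Covariant observables and fibers

A random symbol $a(x,p)$ is *covariant* if a spatial translation of the noise translates $a$ in $x$. We let $a_t$ be the same symbol evaluated on the noise shifted by time $t$, and abbreviate $\langle a\rangle_t:=\mathbb E\langle\psi_t,\mathrm{Op}(a_t)\psi_t\rangle$.

Let $S^m$ be the class of smooth covariant symbols with
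$$\big(\mathbb E|\partial_x^\alpha\partial_p^\beta a(0,p)|^q\big)^{1/q}\lesssim[p]^m\qquad\text{for all }\alpha,\beta\text{ and all }q<\infty .$$
By Sobolev embedding, all derivatives of such a symbol have a common polynomial growth rate, with random constants that have all moments. Thus the operator manipulations below are legitimate on the vectors $\psi_t$.

The symbol of $\mathrm{Op}(a)\mathrm{Op}(b)$ lies in $S^{m+m'}$ if $a\in S^m$ and $b\in S^{m'}$. For $\hbar=0$ this is Hölder's inequality. For $\hbar=1$ one integrates by parts in the Moyal integral until it converges absolutely, and then uses the inequalities of Minkowski and Hölder. Since $V\in S^0$, the map $\mathcal B_0$ preserves $S^m$.

We write $\mathcal O(m)$ for the sum of an element of $S^m$ and a deterministic function bounded by a multiple of $[p]^m$.

The fiber with label $\kappa\in\mathbb R^d$ consists of the symbols $e^{i\kappa\cdot x}a$ with $a$ covariant. The operator $\mathcal B_t$ commutes with the factor $e^{i\kappa\cdot x}$, and
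$$\mathrm{Op}(e^{i\kappa\cdot x}a)=e^{i\kappa\cdot X}\,\mathrm{Op}\big(a(x,p+\hbar\kappa/2)\big).\tag{4.1}$$

Finally, let $\mathfrak H$ be the Hilbert space of covariant symbols with norm $\|a\|_{\mathfrak H}^2:=\int\mathbb E|a(0,p)|^2dp$. For $\hbar=1$ this is the familiar Hilbert–Schmidt norm per unit volume; compare [4].

**Lemma 4.1.** *Let $U$ be a propagator for $V$, or for $V$ plus a deterministic potential linear in $x$. Conjugation by $U$ is unitary on $\mathfrak H$, and*
$$|\mathbb E\langle U\psi,\mathrm{Op}(a)U\psi\rangle|\le c_\psi\|a\|_{\mathfrak H},$$
*where $c_\psi$ is the $L^2$ norm of the momentum density of $\psi$.*

*Proof.* The propagator is covariant up to a phase, so conjugation preserves covariance.

For $\hbar=1$, let $Q$ be a unit cube. By stationarity and Plancherel's theorem,
$$(2\pi)^{-d}\|a\|_{\mathfrak H}^2=\mathbb E\|\mathrm{Op}(a)1_Q\|_{HS}^2=\mathbb E\|1_Q\mathrm{Op}(a)\|_{HS}^2 .$$
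The first form is invariant under left multiplication by a unitary, and the second under right multiplication. For $\hbar=0$, invariance follows from Liouville's theorem and stationarity.

If $b$ is the conjugated symbol, then $\mathbb Eb$ depends on $p$ only. So $\mathbb E\langle\psi,\mathrm{Op}(b)\psi\rangle$ is the integral of $\mathbb Eb$ against the momentum density of $\psi$. Apply the Cauchy–Schwarz inequality. ∎

The state $\psi_t$ is correlated with the potential. Nevertheless, random observables are controlled by the moments
$$\mu_m(t):=\langle[P]^m\rangle_t .$$

**Lemma 4.2.** *Let $a=\mathcal O(m)$ and $m'>m$.*

*i. If $m'\ge0$, then $\|\mathrm{Op}(a_t)\psi_t\|_*\lesssim\mu_{2m'}(t)^{1/2}$ and $|\langle a\rangle_t|\lesssim\mu_{m'}(t)$.*

*ii. If $m'<0$, then $\|\mathrm{Op}(a_t)\psi_t\|_*\lesssim\mu_{2m'}(t)^{1/4}$.*

*The bounds are uniform in $t$ and over bounded families of symbols.*

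*Proof.* The deterministic part of $a$ satisfies the bounds trivially, so let $a\in S^m$. Put
$$R:=\mathrm{Op}(a_t)[P]^{-m'},\qquad\phi:=[P]^{m'}\psi_t,\qquad\beta_q:=\mathbb E\langle\phi,(R^*R)^q\phi\rangle .$$
The Cauchy–Schwarz inequality gives $\beta_q^2\le\beta_{q-1}\beta_{q+1}$, and hence $\beta_1\le\beta_0^{1-1/q}\beta_q^{1/q}$.

Now $\beta_q=\langle c\rangle_t$ for a symbol $c\in S^{2m'-2q(m'-m)}$. For large $q$ this symbol belongs to $\mathfrak H$, so Lemma 4.1 bounds $\beta_q$ uniformly in $t$. Since $\beta_0=\mu_{2m'}(t)$ is bounded below if $m'\ge0$ and bounded above if $m'<0$, both norm estimates follow.

For the estimate on $\langle a\rangle_t$, write $\mathrm{Op}(a)=[P]^{m'/2}\mathrm{Op}(\tilde a)$ with $\tilde a\in S^{m-m'/2}$. Then apply the norm estimate to $\tilde a$, with $m'/2$ in place of $m'$. ∎

### 4.2 Perturbation around the kinetic limit

Given $f\in\Sigma^m$, we will construct a random observable $F$, close to $f$, whose drift under the true dynamics is
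$$Mf+\mathcal O(m-7).$$
Here $M$ is the kinetic operator. It acts at order $m-3$ on the direction of $p$ and at order $m-\nu$ on its length, so the error is smaller than both effects.

Applied to powers of $|p|$, this gives an asymptotically closed hierarchy of moment equations. The first equation of the hierarchy has an error of negative order, which Section 7 shows to be negligible. The position is then expressed as a martingale by inverting $M$ on the function $p$.

## 5. Kinetic limit: The Boltzmann operator at large momentum

All integrals over variables $u$, $u'$, $u_j$ below run over $[-\frac12,\frac12]$. For $f\in\Sigma^m$ set
$$A(k,q):=-i\int du'\;k\cdot\nabla f(q+\hbar u'k),$$
$$(Mf)(p):=\int_0^\infty ds\int\frac{dk}{(2\pi)^d}\,\hat C(s,k)\int du\;ik\cdot\nabla_q\big[e^{isk\cdot q}A(k,q)\big]_{q=p-\hbar uk}.\tag{5.1}$$
For $\hbar=1$ the integrals over $u$ and $u'$ can be performed. One finds the linear Boltzmann operator
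$$(Mf)(p)=\int dp'\,r(p,p')\,[f(p')-f(p)],\qquad r(p,p')=\int_{\mathbb R}\frac{ds}{(2\pi)^d}\,e^{is(p'^2-p^2)/2}\,\hat C(s,p'-p).$$
For $\hbar=0$, $M$ is a Fokker–Planck operator.

We will repeatedly use the decay of Fourier transforms. If $\mathsf a$ is a Schwartz function of $(k_1,\dots,k_l)$, then for every $N$
$$\Big|\int dk\;e^{i\sum_\ell\delta_\ell k_\ell\cdot p}\,\mathsf a(k)\Big|\lesssim\prod_\ell[\delta_\ell\,p]^{-N},\tag{5.2}$$
with a constant given by a Schwartz seminorm of $\mathsf a$. In (5.1), it follows that the $s$-integral contributes a factor $[p]^{-1}$, and that each power of $s$ contributes another. Polynomial factors in $k$ are absorbed by $\hat C$ and will not be displayed.

**Lemma 5.1** *[Asymptotics of $M$]. Let $f\in\Sigma^m$. Then $|Mf|\lesssim[p]^{m-3}$, and the following hold for $r=|p|\ge1$.*

*i. If $d\ge2$, and $\Delta_S$ is the Laplacian on the unit sphere, then*
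$$Mf=Br^{-3}\Delta_Sf+O(r^{m-\nu}).$$

*ii. If $f=\varphi(p^2/2)$ with $|\varphi^{(j)}(E)|\lesssim(1+E)^{m/2-j}$ for $j\ge1$, then*
$$Mf=Lf+O(r^{m-\nu-1}),\qquad L:=D\,r^{1-d}\partial_r\,r^{d+1-\nu}\partial_r .$$
*For $d=1$, the same holds if $f$ agrees with such a function on each of the two half-lines $\pm p\ge1$.*

*Proof.* Regard $\hbar\in[0,1]$ as a continuous parameter. The integrand of (5.1) is $\hat C(s,k)e^{isk\cdot p}$ times an amplitude. The $j$-th derivative of this amplitude in $\hbar$ is bounded, together with its $k$-derivatives, by $[p]^{m-1}(s+[p]^{-1})^{j+1}$. The case $j=0$ gives the first claim.

*i.* The first $\hbar$-derivative at $\hbar=0$ is linear in $(u,u')$ and integrates to zero. So we may set $\hbar=0$ at the price of an error $O(r^{m-5})$. This leaves
$$\nabla_p\cdot(\mathsf D\nabla_pf),\qquad\mathsf D(p)=-\int_0^\infty(\nabla_x^2C)(s,sp)\,ds.$$
Since $C(s,\cdot)-C(0,\cdot)=O(s^{\nu-3})$, replacing $C(s,\cdot)$ by $C(0,\cdot)$ costs $O(r^{m-\nu})$. After this replacement the longitudinal part of $\mathsf D$ is the integral of a total derivative and vanishes. The transverse part is $B/r$ times the identity.

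*ii.* For radial $f$ we have $A(k,q)=-i(k\cdot q)\chi(k,q)$, where $\chi$ is the mean of $\varphi'$ over the interval with endpoints $|q\pm\hbar k/2|^2/2$. The function $\chi$ is even in $k$ and of order $m-2$ in $q$. Each derivative in $q$ or $\hbar$ lowers this order by one. An integration by parts gives
$$\int_0^\infty ds\,\hat C(s,k)e^{isk\cdot q}A(k,q)=\chi(k,q)\Big(\hat C(0,k)+\int_0^\infty ds\,\partial_s\hat C(s,k)\,e^{isk\cdot q}\Big).$$
The first term contributes nothing to (5.1), because the resulting integrand is odd under $(k,u)\mapsto(-k,-u)$.

In the second term, write
$$\partial_sC=s^{\nu-4}C_*+O(s^{\nu-3}),\qquad C_*:=\partial_t^{\nu-3}C(0+,\cdot).$$
By (5.2), this term contributes $O(r^{m-\nu})$ to $Mf$. Setting $\hbar=0$ and keeping only $C_*$ each produce an error smaller by a factor $r^{-1}$. What remains is
$$\nabla_p\cdot\Big(\varphi'(p^2/2)\int_0^\infty ds\,s^{\nu-4}(\nabla C_*)(sp)\Big)=\nabla_p\cdot\Big(D\,r^{3-\nu}\varphi'(p^2/2)\,\frac pr\Big)=Lf.$$

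Finally, let $d=1$. Changing $f$ outside the half-line containing $p$ affects (5.1), for large $|p|$, only through momenta $|k|\gtrsim|p|$. Their contribution is $O(r^{-N})$ for every $N$. ∎

For later use we note that
$$Lr^m=Dm(m+d-\nu)\,r^{m-\nu}.\tag{5.3}$$

## 6. Results from expansions

**Proposition 6.1** *[Corrected observables]. Let $f\in\Sigma^m$ with $m>0$. There are covariant symbols $F$ and $\mathcal LF$, linear in $f$ and measurable with respect to the noise up to time $0$, such that*
$$F-f\in S^{m-3/2},\qquad\mathcal LF=Mf+\mathcal O(m-7).\tag{6.1}$$
*For every $\kappa\in\mathbb R^d$, the process*
$$U_t^*\mathrm{Op}(e^{i\kappa\cdot x}F_t)\psi_t-\int_0^tds\;U_s^*\mathrm{Op}\big(e^{i\kappa\cdot x}(\mathcal LF+i\kappa\cdot p\,F)_s\big)\psi_s\tag{6.2}$$
*is a square-integrable martingale. The bounds in (6.1) are uniform for $f$ in bounded subsets of $\Sigma^m$.*

The proof occupies the rest of this section.

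### 6.1 Survey of the expansion

Let $(T_sa)(x,p):=a(x+sp,p)$ be the free evolution. Starting from $f^{0}:=f$, define for $n\ge1$
$$g^{n}:=\mathcal B_0f^{n-1},\qquad f^{n}:=\int_0^\infty ds\;T_s\,\mathbb E_0\big[g^{n}_s-\mathbb Eg^{n}\big].\tag{6.3}$$
By induction, $g^n$ depends only on the noise in the time interval $[-1,0]$. Hence the integrand vanishes for $s\ge1$.

To make (6.3) explicit, write $V(s,x)=\int e^{ik\cdot x}\hat V(s,dk)$. Iterating (6.3) produces vertices at times $s_1\ge\dots\ge s_n\ge0$, with momenta $k_1,\dots,k_n$. Since $V(s)$ is measurable at time $s$, the nested conditional expectations combine into one. We obtain
$$f^n(x,p)=\int ds\int\mathbb E_0[\mathcal W_n]\;e^{i\sum_jk_j\cdot(x+s_jp)}\,A_n(s,k,p).\tag{6.4}$$
Here $\mathcal W_0=1$, and $\mathcal W_j$ is obtained by multiplying $\mathcal W_{j-1}$ by $\hat V(s_j,dk_j)$ and subtracting the mean. Formula (2.2) gives the amplitude:
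$$A_n=\int du\;e^{i\hbar\sum_ju_j\phi_j}\Big[\prod_{j=1}^n(\phi_j-ik_j\cdot\nabla)f\Big]\Big(p+\hbar\sum_ju_jk_j\Big),\qquad\phi_j:=\sum_{l<j}(s_l-s_j)\,k_l\cdot k_j.$$

Put $\delta:=s_1-s_n$. We have $\phi_1=0$, every other $\phi_j$ is $O(\delta)$, and every gradient lowers the order of $f$ by one. Therefore, for bounded $\delta$,
$$|\partial_k^\gamma\partial_p^\beta A_n|\lesssim(1+|k|)^{c}\,[p]^{m-1}\big(\delta+[p]^{-1}\big)^{n-1},\tag{6.5}$$
where $c$ depends on $n,m,\beta,\gamma$.

Next, expand $\mathcal W_n$ in Wick monomials; see [11] for the Gaussian calculus used here. The result is a sum over partial pairings of the vertices. A line joining $a$ and $b$ carries the factor $(2\pi)^{-d}\hat C(s_a-s_b,k_a)\,\delta(k_a+k_b)$, and unpaired vertices are *open*. Subtracting the means removes exactly the pairings in which some initial segment $\{1,\dots,j\}$, $j\le n$, is completely paired within itself.

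The operation $\mathbb E_0$ replaces each open factor $\hat V(s_j)$ by $\mathbb E_0\hat V(s_j)$, which vanishes for $s_j\ge1$. Lines vanish if their duration exceeds one. Consequently, all times in (6.4) lie in $[0,n]$.

### 6.2 Diagrams with open vertices

We claim that
$$f^n\in S^{m-1-n/2}.\tag{6.6}$$
Consider the second moment of the contribution of one partial pairing to (6.4). It is a sum over diagrams made of two copies of the pairing, with the open vertices of one copy joined to those of the other. Each such diagram has $2n$ times, matched in pairs by $n$ lines.

The factor attached to each line is a Schwartz function of its momentum $k_\ell$, uniformly in the times. The total phase is $\exp(i\sum_\ell\delta_\ell k_\ell\cdot p)$, where $\delta_\ell$ is the signed time difference along the line $\ell$. By (6.5) and (5.2), the momentum integral is bounded by a multiple of
$$[p]^{2m-2}\prod_{\ell=1}^n[\delta_\ell\,p]^{-2}.$$
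Integration over the times in $[0,n]$ gives one factor $[p]^{-1}$ for each line. Thus $\mathbb E|f^n|^2\lesssim[p]^{2m-2-n}$.

Derivatives in $x$ and $p$ either act on $A_n$ or produce factors $k_j$ and $s_jk_j$, so they obey the same bound. All $L^q$ norms of a Gaussian polynomial of fixed degree are equivalent [11]. This proves (6.6).

### 6.3 Irreducible diagrams

The function $\mathbb Eg^n$ is given by the same rules, with $s_n=0$ and with no open vertex. It vanishes for odd $n$. For even $n$ it is the sum over complete pairings in which no proper initial segment is paired within itself. These are the irreducible pairings of [5]. For $n=2$, comparison with (5.1) shows that
$$\mathbb Eg^2=Mf .$$

The lines of an irreducible pairing cover the interval $[0,s_1]$, so $\delta\le\sum_\ell|\delta_\ell|$. By (5.2), the momentum integral therefore decays like any power of $[\delta p]^{-1}$. Using (6.5) and integrating over the $n-1$ free times, we get
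$$|\mathbb Eg^n|\lesssim[p]^{m-1}\int_0^n d\delta\;\delta^{n-2}\big(\delta+[p]^{-1}\big)^{n-1}[\delta p]^{-2n}\lesssim[p]^{m+1-2n}.\tag{6.7}$$
For $n\ge4$ this is at most of order $[p]^{m-7}$.

### 6.4 Proof of Proposition 6.1

Set
$$F:=\sum_{n=0}^{12}f^n,\qquad\mathcal LF:=\sum_{n=1}^{12}\mathbb Eg^n+g^{13}.$$
By (6.6), $F-f\in S^{m-3/2}$ and $g^{13}=\mathcal B_0f^{12}\in S^{m-7}$. Together with (6.7), this gives (6.1).

Write $\tilde g^n:=g^n-\mathbb Eg^n$. For $0\le t\le t'$, the definition (6.3) says that
$$T_tf^n_t+\int_0^tT_s\tilde g^n_s\,ds=\mathbb E_t\int_0^{t'+1}T_s\tilde g^n_s\,ds,$$
which is a martingale in $t$. Undoing the free evolution, we see that the symbol process $F_t$ has drift
$$-p\cdot\nabla_xF_t-\sum_{n=1}^{12}\tilde g^n_t .$$

The propagator is adapted, and it is differentiable in time by (2.1). So the drift of $U_t^*\mathrm{Op}(e^{i\kappa\cdot x}F_t)U_t\psi$ is the sum of the drift of the symbol and the derivative (2.1). To justify this product rule, split each increment along a partition of $[0,t]$ into the change of the symbol and the change of the propagator. The resulting Riemann sums converge by (6.6) and the moment bounds of Section 2.3.

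The two contributions add up to $e^{i\kappa\cdot x}$ times
$$i\kappa\cdot p\,F+\mathcal B_0F-\sum_{n=1}^{12}\tilde g^n=i\kappa\cdot p\,F+\mathcal LF,$$
evaluated at time $t$. Here we used $\mathcal B_0F=\sum_{n=1}^{13}g^n$. This proves (6.2). ∎

## 7. Analysis at low momentum

The expansion says nothing about bounded momenta. This is where Assumption B is used again.

**Proposition 7.1** *[Escape]. For every continuous function $g(p)$ with compact support,*
$$\lim_{t\to\infty}\frac1t\int_0^t\langle g\rangle_s\,ds=0.$$

*Proof.* We may assume that $0\le g\le1$. The proof has three steps.

*Step 1: an invariant observable.* By Lemma 4.1, the formula
$$\mathrm{Op}(\mathcal U_ta):=U_t^*\mathrm{Op}(a_t)U_t$$
defines a unitary group on $\mathfrak H$. It is measurable, hence strongly continuous. By the mean ergodic theorem, $t^{-1}\int_0^t\mathcal U_sg\,ds$ converges in $\mathfrak H$ to an invariant vector $G$, and the limit is the same for $t\to+\infty$ and $t\to-\infty$. Passing to an almost surely convergent subsequence shows that $0\le\mathrm{Op}(G)\le1$. By Lemma 4.1, it suffices to prove that
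$$\mathbb E\langle\psi,\mathrm{Op}(G)\psi\rangle=0.\tag{7.1}$$

For $s\ge0$, the symbol $\mathcal U_sg$ depends only on the noise after time $-1$. For $s\le0$, it depends only on the noise before time $0$. The corresponding conditional expectations commute, so $G$ depends only on the noise in $[-1,0]$. Invariance gives, almost surely,
$$\mathrm{Op}(G)=U_2^*\,\mathrm{Op}(G_2)\,U_2,\tag{7.2}$$
and neither $G$ nor $G_2$ depends on the noise in the time interval $(0,1)$.

*Step 2: adding a force.* Let $w$ be smooth with compact support in $(0,1)\times\mathbb R^d$. By the Cameron–Martin theorem, the shift $W\mapsto W+w$ preserves null sets. It leaves $G$ and $G_2$ unchanged, and it replaces $V$ by $V+K*w$. Hence (7.2) remains true when $U_2$ is replaced by the propagator for $V+K*w$.

Take
$$w(t,x)=b\,\eta(t)\,x_1\,\zeta(x/R),$$
where $b\ge1$ and $\zeta$ is a cutoff equal to one on the unit ball. By Assumption B we can choose $\eta$ with $\int\eta\cdot\int K=1$. Since $K$ is radial, we have
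$$(K*w)(t,x)=b\,\mathsf f(t)\,x_1\qquad\text{for }|x|\le R-1,$$
where $\mathsf f$ is supported in $(0,2)$ and $\int\mathsf f=1$.

Let $U^b_t$ be the propagator for $V+b\,\mathsf f(t)x_1$, and let $R\to\infty$ along the integers. The propagators converge strongly to $U_t^b$. For $\hbar=1$ this follows from Duhamel's formula and the bound $|K*w|\lesssim b(1+|x|)$. For $\hbar=0$, each trajectory is eventually independent of $R$. We conclude that, for every $b\geq1$,
$$\mathbb E\langle\psi,\mathrm{Op}(G)\psi\rangle=\mathbb E\langle U_2^b\psi,\mathrm{Op}(G_2)U_2^b\psi\rangle.\tag{7.3}$$

*Step 3: a strong force.* By (2.3), $|\nabla V(t,x)|\le Z(1+|x|)^{1/2}$ for $0\le t\le2$, with $Z$ almost surely finite. Put $y:=\sup_{0\le t\le2}\|(1+|X|)U_t^b\psi\|$. The equations of motion for $P$ and $X$ give
$$\Big\|\Big(P+be_1\int_0^t\mathsf f\Big)U^b_t\psi\Big\|\lesssim1+Zy^{1/2},\qquad y\lesssim b+Zy^{1/2},$$
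with constants independent of $b$. Hence $y\lesssim b+Z^2$, and $\|(P+be_1)U_2^b\psi\|=o(b)$ almost surely. By bounded convergence, for each fixed $\varrho$,
$$\lim_{b\to\infty}\|1_{\{|P|\le\varrho\}}U_2^b\psi\|_*=0 .$$

Now insert $1=1_{\{|P|\le\varrho\}}+1_{\{|P|>\varrho\}}$ to the right of $\mathrm{Op}(G_2)$ in (7.3). The first part tends to zero as $b\to\infty$, because $\|\mathrm{Op}(G_2)\|\le1$. By Lemma 4.1, the second part is at most $c_\psi$ times the $\mathfrak H$-norm of the symbol of $\mathrm{Op}(G)1_{\{|P|>\varrho\}}$, uniformly in $b$. This norm tends to zero as $\varrho\to\infty$, which proves (7.1). ∎

It follows that the time average of $\mu_{-\epsilon}$ tends to zero for every $\epsilon>0$. By Lemma 4.2 *ii* and Jensen's inequality,
$$\int_0^t\|\mathrm{Op}(a_s)\psi_s\|_*\,ds=o(t)\qquad\text{if }a=\mathcal O(m)\text{ with }m<0.\tag{7.4}$$
This remains true if $a$ depends on $s$ and $t$ within a bounded family.

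## 8. Proof of main results

### 8.1 Proof of Theorem 3.1

We show by induction on $j\ge0$ that
$$\mu_{\nu j}(t)\sim(\nu^2Dt)^j\prod_{i=0}^{j-1}\Big(i+\frac d\nu\Big).\tag{8.1}$$
The case $j=0$ is trivial. For $j\ge1$, put $m=\nu j$ and apply Proposition 6.1 to $f=[p]^m$. Lemma 5.1 *ii* and (5.3) give
$$\mathcal LF=\nu^2D\,j\Big(j-1+\frac d\nu\Big)[p]^{m-\nu}+\mathcal O(m-\nu-1).$$
Taking expectations in (6.2) with $\kappa=0$, we have
$$\langle F\rangle_t=\langle F\rangle_0+\int_0^t\langle\mathcal LF\rangle_s\,ds .$$

By Lemma 4.2 *i* and Jensen's inequality,
$$\langle F\rangle_t=\mu_m(t)+O\big(\mu_m(t)^{1-1/m}\big).$$
The error term in $\mathcal LF$ contributes $o(t^j)$ to the integral. For $j=1$ this is (7.4). For $j\ge2$, the contribution is bounded by a multiple of $\int_0^t\mu_{m-\nu-1/2}$, which is $o(t^j)$ by the induction hypothesis and Jensen's inequality. The main term now gives (8.1).

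The products in (8.1) are the moments of the Gamma distribution with shape $d/\nu$, and this distribution is determined by its moments. Since $[p]-|p|$ is bounded, convergence in distribution follows. Uniform integrability then gives the convergence of all positive moments. ∎

Combining the theorem with Lemma 4.2, we obtain, for every $\epsilon>0$,
$$\|\mathrm{Op}(a_t)\psi_t\|_*\lesssim(1+t)^{m/\nu+\epsilon}\qquad\text{if }a=\mathcal O(m)\text{ with }m\ge0.\tag{8.2}$$

### 8.2 Proof of Theorem 3.2

Define a vector-valued function $h$, a sign $\varsigma$ and a scale $\sigma(t)$ as follows:
$$\begin{aligned}d\ge2:&\qquad h=\frac{[p]^3\,p}{(d-1)B},&&\varsigma=-1,&&\sigma(t)=t^{(\nu+5)/(2\nu)};\\ d=1:&\qquad h=\frac{[p]^\nu\,p}{2(\nu+1)D},&&\varsigma=+1,&&\sigma(t)=t^{1+1/\nu}.\end{aligned}$$
Let $F$ be the corrected observable of $h$, defined componentwise. By Lemma 5.1 and Proposition 6.1,
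$$\mathcal LF=\varsigma p+e,\qquad e=\begin{cases}\mathcal O(4-\nu),&d\ge2,\\ \mathcal O(0),&d=1.\end{cases}$$
In every case
$$\int_0^t\|\mathrm{Op}(e_s)\psi_s\|_*\,ds=o(\sigma(t)).$$
This follows from (7.4) if $d\ge2$ and $\nu=5$, and from (8.2) otherwise.

Let $Y_t:=U_t^*\mathrm{Op}(F_t)\psi_t$, and let $\mathcal M_t$ be the martingale (6.2) with $\kappa=0$, minus its initial value. Since
$$U_t^*X\psi_t=X\psi+\int_0^tU_s^*P\psi_s\,ds,\tag{8.3}$$
we get
$$\|\varsigma\,U_t^*X\psi_t-Y_t+\mathcal M_t\|_*=o(\sigma(t)).\tag{8.4}$$

The orthogonality of martingale increments gives
$$\|Y_t\|_*^2=\|Y_0\|_*^2+\|\mathcal M_t\|_*^2+2\,\mathrm{Re}\int_0^tds\;\mathbb E\big\langle\mathrm{Op}(F_s)\psi_s,\mathrm{Op}(\varsigma p+e_s)\psi_s\big\rangle.$$
In the integral, the terms containing $F-h$ or $e$ are of strictly lower order than $h\cdot p$. By (8.2), therefore,
$$\|Y_t\|_*^2-\|\mathcal M_t\|_*^2=2\varsigma\int_0^t\langle h\cdot p\rangle_s\,ds+o(\sigma(t)^2).\tag{8.5}$$
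By Theorem 3.1, the integral in (8.5) is asymptotic to a positive multiple of $\sigma(t)^2$.

*i.* For $d\ge2$ we have $\|Y_t\|_*\lesssim t^{4/\nu+\epsilon}=o(\sigma(t))$. Then (8.4) and (8.5) give
$$\langle|X|^2\rangle_t\sim\|\mathcal M_t\|_*^2\sim2\int_0^t\langle h\cdot p\rangle_s\,ds,$$
which is the claim. For $\nu=5$, the constant follows from $\langle|P|^5\rangle_s\sim5dDs$.

*ii.* For $d=1$, the upper bound follows from (8.3) and Theorem 3.1. For the lower bound, Theorem 3.1 applied to $h$ and (8.2) applied to $F-h$ show that $\|Y_t\|_*\lesssim\sigma(t)$. By (8.5), $\|Y_t\|_*^2-\|\mathcal M_t\|_*^2\ge c\,\sigma(t)^2$ for large $t$, with $c>0$. Hence
$$\|Y_t\|_*-\|\mathcal M_t\|_*\ge\frac{c\,\sigma(t)^2}{2\|Y_t\|_*}\gtrsim\sigma(t),$$
and (8.4) completes the proof. ∎

### 8.3 Proof of Theorem 3.3

Fix $\xi$ and a large time $T$. We work in the fiber $\kappa=\xi/T$. Put $\lambda:=|\xi|^2/(d(d-1)B)$, and let $\alpha,\beta$ solve
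$$\alpha'=25D\alpha^2-\lambda,\qquad\beta'=-5dD\,\alpha,\qquad\alpha(1)=\beta(1)=0$$
on $[0,1]$. Explicitly,
$$\alpha(\tau)=\frac{v|\xi|}{25D}\tanh\big(v|\xi|(1-\tau)\big)\ge0,\qquad\beta(0)=\frac d5\log\cosh(v|\xi|).$$
This is the usual Riccati system for a squared Bessel process. For $0\le t\le T$, set
$$f_0(t,p):=\exp\big(-\alpha(t/T)[p]^5/T-\beta(t/T)\big).$$
For $\nu=5$ and $y=|p|^5$, we have $L=25Dy\,\partial_y^2+5dD\,\partial_y$. Therefore
$$\partial_tf_0+Lf_0-\frac{|\kappa|^2|p|^5}{d(d-1)B}\,f_0=0\qquad\text{for }|p|\ge1.\tag{8.6}$$

With $h$ as in Section 8.2, define two angular corrections,
$$f_1:=i(\kappa\cdot h)f_0,\qquad f_2:=-\frac{[p]^6}{2d(d-1)B^2}\Big((\kappa\cdot p)^2-\frac{|\kappa|^2|p|^2}d\Big)f_0 .$$
They are eigenfunctions of $\Delta_S$ with eigenvalues $-(d-1)$ and $-2d$. Hence, for $|p|\ge1$,
$$B|p|^{-3}\Delta_S(f_1+f_2)+i\kappa\cdot p\,(f_0+f_1)=-\frac{|\kappa|^2|p|^5}{d(d-1)B}\,f_0.\tag{8.7}$$
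The functions $Tf_0$, $Tf_1$ and $T^2f_2$ are bounded in $\Sigma^5$, $\Sigma^4$ and $\Sigma^8$, respectively, uniformly in $t$ and $T$.

Let $F$ be the corrected observable of $f_0+f_1+f_2$. It now depends explicitly on $t$. By linearity, this adds to the drift in (6.2) the term $\partial_tF$, which is the corrected observable of $\partial_t(f_0+f_1+f_2)$. We claim that
$$\partial_tF+\mathcal LF+i\kappa\cdot p\,F=T^{-1}\mathcal O(-1)+T^{-2}\mathcal O(\tfrac92)+T^{-3}\mathcal O(9)+T^{-4}\mathcal O(13).\tag{8.8}$$
Indeed, the leading terms cancel by (8.6) and (8.7), and the remaining ones are as follows.

- The errors in Lemma 5.1 and (6.1), together with the region $|p|\le1$, contribute $T^{-1}\mathcal O(-1)+T^{-2}\mathcal O(3)$.
- The term $i\kappa\cdot p\,(F-f_0-f_1)$ is $T^{-2}\mathcal O(\frac92)+T^{-3}\mathcal O(9)$.
- The term $\partial_t(F-f_0)$ is $T^{-2}\mathcal O(4)+T^{-3}\mathcal O(9)+T^{-4}\mathcal O(13)$.

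By (4.1), the factor $e^{i\kappa\cdot x}$ does not affect the estimates (7.4) and (8.2). The first term of (8.8) integrates to $o(1)$ over $[0,T]$, by (7.4). Each of the other terms has the form $T^{-j}\mathcal O(m)$ with $m<5(j-1)$, so it integrates to $o(1)$ by (8.2). Thus
$$\langle e^{i\kappa\cdot x}F\rangle_T=\langle e^{i\kappa\cdot x}F\rangle_0+o(1).$$

At time $T$ we have $f_0=1$ and $F-1=T^{-1}\mathcal O(4)+T^{-2}\mathcal O(8)$. By (8.2), the left side equals $\langle e^{i\xi\cdot X/T}\rangle_T+o(1)$. Since $\psi$ is fixed, the right side tends to $e^{-\beta(0)}=(\cosh(v|\xi|))^{-d/5}$. ∎

We close by pointing out what the argument leaves open. For $d=1$, the constant in $\langle X^2\rangle_t$ depends on how often the particle reverses its direction during visits to low momentum. Proposition 7.1 shows that these visits occupy a negligible fraction of time, but it does not describe their outcome. This is why Theorem 3.2 *ii* gives the exponent without the constant.
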